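# The perimeter law and a central limit theorem for eigenvalue counts of i.i.d. matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $N\times N$ matrix with i.i.d. complex entries having all moments. We prove that the number of eigenvalues in a bulk Lipschitz domain $\Omega$ has variance $(1+o(1))\sqrt N\,|\partial\Omega|/(2\pi^{3/2})$ and Gaussian fluctuations, on the macroscopic and all mesoscopic scales. The same holds for real entries and fixed domains away from the real axis. No density is assumed, and only two moments match the Gaussian. The best previous variance bound for a fixed domain was $N^{39/40+o(1)}$.

## 1. Results

Let $X=(\xi_{ab}/\sqrt N)_{a,b\le N}$, where the $\xi_{ab}$ are independent copies of a variable $\xi$ with
$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1,\qquad \mathbb E|\xi|^p<\infty\ \text{ for all }p .$$
In the *complex case* we assume $\mathbb E\xi^2=0$, and $\mathbb D_*$ denotes the open unit disc. In the *real case* $\xi$ is real, and $\mathbb D_*$ denotes the open upper half of the unit disc. Gaussian $\xi$ gives the Ginibre ensembles.

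Fix $\varepsilon\in(0,1/2]$ and a bounded Lipschitz domain $\Omega_0$. We consider domains
$$\Omega=z_N+\rho_N\Omega_0,\qquad N^{-1/2+\varepsilon}\le\rho_N\le1,$$
contained in a fixed compact subset of $\mathbb D_*$. Put $n=\rho_N\sqrt N$, so that $N^\varepsilon\le n\le\sqrt N$. Let $\mathcal N_\Omega$ be the number of eigenvalues of $X$ in $\Omega$.

### Previous results

For the complex Ginibre ensemble, $\mathcal N_\Omega$ is asymptotically Gaussian with variance proportional to the perimeter; see the account in [GLX]. Goel, Lopatto and Xie [GLX] proved the same for the real Ginibre ensemble. They recorded the central limit theorem for general i.i.d. entries as an open problem. Tao and Vu [TV2] proved it for small discs when four moments match the complex Gaussian. Without moment matching, central limit theorems were known for smooth test functions [CES].

Cipolloni, Erdős and Kolupaiev [CEK] proved $\operatorname{Var}\mathcal N_\Omega\le n^{2-1/20}N^{o(1)}$ in the complex case. For a fixed domain this is $N^{1-1/40+o(1)}$, and their bound in the real case is $N^{1-1/106+o(1)}$. They conjectured that the true order is $\sqrt N$, a property called *class I hyperuniformity*. Lachièze-Rey [L] obtained the bound $n^{1+o(1)}$ for discs with $n=N^b$, $b<1/8$, after averaging over the centre.

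### New results

**Theorem 1.** In the complex case, and in the real case with $\Omega$ independent of $N$,
$$\frac{\mathcal N_\Omega-N|\Omega|/\pi}{(\sqrt N\,|\partial\Omega|)^{1/2}}\longrightarrow \mathrm{Normal}\Big(0,\frac1{2\pi^{3/2}}\Big)$$
in distribution and in all moments. In particular,
$$\operatorname{Var}\mathcal N_\Omega=(1+o(1))\,\frac{\sqrt N\,|\partial\Omega|}{2\pi^{3/2}} .$$

This follows from a comparison theorem valid in both cases and on all the scales above. Put $S=(\mathcal N_\Omega-N|\Omega|/\pi)/\sqrt n$.

**Theorem 2.** There is $c=c(\varepsilon)>0$ such that, for even $p$, integers $1\le q\le p$ and large $N$,
$$|\mathbb E S^q-\mathbb E^{\rm Gin}S^q|\le N^{-c}\,(1+\mathbb E^{\rm Gin}S^p).$$

**Corollary 3.** In the complex case, fix $\tau,D>0$ and a compact subset of the unit disc. For large $N$, with probability at least $1-N^{-D}$, every disc $B$ in that set satisfies
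$$\big|\mathcal N_B-N|B|/\pi\big|\le N^\tau\big(1+(N|B|)^{1/4}\big).$$

We do not treat domains that meet the unit circle or, in the real case, the real axis.

### Method

We follow the scheme of Bourgade, Yau and Yin [BYY]: Hermitize, regularize the logarithm, and compare moments with the Ginibre ensemble through a Gronwall inequality. There, the third moment is assumed to vanish and fourth-order terms are bounded by their size. Here both kinds of terms must be shown to be small. We add two ingredients.

* Eigenvalue statistics are invariant under unitary conjugation. Hence their *expected derivative tensors* are almost invariant, even for non-Gaussian entries. Invariant theory then removes the third-order terms and reduces the fourth-order terms to two explicit operators (Section 6). These operators act weakly on the count (Section 5).
* An integration by parts in the style of Malliavin calculus, along the lowest singular vectors, controls scales below the eigenvalue spacing (Section 3). This handles the sharp boundary (Section 4).

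The continuous form of self-consistent comparison is due to Knowles and Yin [KY].

## 2. Preliminaries

We write $A\prec B$ if $\mathbb P(|A|>N^\tau B)\le N^{-D}$ for all fixed $\tau,D>0$ and large $N$, uniformly in deterministic parameters. For quantities bounded polynomially in $N$ and $\|X\|$, this relation passes to expectations and to integrals over a parameter, up to errors $O(N^{-D})$. We call such errors *negligible*. The letter $c$ denotes positive constants depending only on $\varepsilon$. Set
$$\kappa=\varepsilon/100,\qquad \ell=N^{-1/2+\kappa}.$$

### 2.1 Known estimates

Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $X-z$. Let $u_i,v_i$ be unit singular vectors, with $(X-z)v_i=\sigma_iu_i$. Primes refer to a second point $z'$. The following hold in both cases, uniformly for $z,z'$ in a compact subset of the unit disc, with a small constant $c_0>0$.

**(A1)** $\|X\|\prec1$ and $\#\{i:\sigma_i\le t\}\prec1+Nt$. Also $\|u_i\|_\infty+\|v_i\|_\infty\prec N^{-1/2}$ for $i\le c_0N$.

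**(A2)** $|\langle u_i,v_j\rangle|\prec N^{-1/2}+\delta_{ij}\sigma_i$ for $i,j\le c_0N$.

**(A3)** There is $\delta=\delta(\kappa)>0$ such that $|\langle u_i,u'_j\rangle|+|\langle v_i,v'_j\rangle|\prec N^{-2\delta}$ whenever $|z-z'|\ge\ell$ and $i,j\le N^\delta$.

**(A4)** For each $D$ there is $C$ such that $\mathbb P(\sigma_1\le N^{-C})\le N^{-D}$ for large $N$.

Item (A1) consists of standard consequences of the local law for the Hermitization [AEK, CEHS].

Item (A2) is [CEHS, Theorem 2.2] with deformation $-z$ and observable $I$. The deterministic diagonal term in that theorem is a smooth odd function of the $i$-th quantile. It is therefore $O(i/N)$, and $i/N\prec\sigma_i+1/N$ by (A1).

Item (A3) follows from the bound $\prec(N|z-z'|^2)^{-1}$ on the squared overlaps. This is [CEX, Corollary 3.6] for small indices, extended to bulk indices in [CEK]. Item (A4) is [TV1, Theorem 2.1].

Estimates (A1)–(A3) depend on $\xi$ only through its moment bounds. They hold uniformly for
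$$X(s)=sX+\sqrt{1-s^2}\,X^{\rm Gin},\qquad 0\le s\le1,$$
where $X^{\rm Gin}$ is an independent Ginibre matrix of the same class. All estimates below are uniform in $s$, except that Proposition 9 uses (A4) and is needed only for $s=0,1$.

### 2.2 Weighted bounds

Define the $2N\times2N$ matrices
$$H_z=\begin{pmatrix}0&X-z\\(X-z)^*&0\end{pmatrix},\qquad J=\begin{pmatrix}0&I\\0&0\end{pmatrix},\qquad \hat X=\begin{pmatrix}0&X\\0&0\end{pmatrix}.$$
For $N^{-4/3}\le\eta\le N^{-1}$ and bounded nonreal $w$, put
$$G=(H_z-\eta w)^{-1},\qquad K=K_z=(|H_z|+\eta)^{-1/2},\qquad m=m(z)=1+\frac1{N(\sigma_1+\eta)} .$$
Then $m\le2/(N\eta)$, and
$$G=K\Gamma K\quad\text{with}\quad\|\Gamma\|\lesssim|\operatorname{Im}w|^{-1}.\tag{2.1}$$

**Lemma 4.**

(a) $N^{-1}\operatorname{Tr}K^2+\max_x\|Ke_x\|^2\prec m$.

(b) $\|KJK\|_{\rm HS}+\|K\hat XK\|_{\rm HS}\prec\sqrt N\,m$, and $\operatorname{Tr}G\hat X\prec N/|\operatorname{Im}w|$.

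(c) $\|K_z\hat XK_{z'}\|_{\rm HS}^2\prec N(m+m')/(|z-z'|+N^{-3})$.

(d) If $\eta=1/N$ and $|z-z'|\ge\ell$, then $\|K_zK_{z'}\|\prec N^{1-\delta/2}$.

(e) The bound $\max_x\|Ke_x\|^2\prec(N\eta)^{-1}$ holds simultaneously for all matrices obtained by changing one entry of $X$ by at most $N^{-2/5}$.

*Proof.* The matrix $K$ is block diagonal. Its blocks have eigenvectors $u_i$ and $v_i$ respectively, with eigenvalues $(\sigma_i+\eta)^{-1/2}$. Part (a) follows from (A1) by dyadic summation. Note that $\sigma_i^{-1}\prec1$ for $i>c_0N$.

For (b) and (c), we have
$$\|K_zJK_{z'}\|^2_{\rm HS}=\sum_{i,j}\frac{|\langle u_i,v'_j\rangle|^2}{(\sigma_i+\eta)(\sigma'_j+\eta)}.\tag{2.2}$$
For $z=z'$, use (A2) when $i,j\le c_0N$ and Parseval's identity otherwise. This gives $\prec Nm^2$. Also $\|K(\hat X-zJ)K\|\le1$, which proves the first claim of (b). The second follows from
$$|\operatorname{Tr}GJ|\lesssim|\operatorname{Im}w|^{-1}\sum_i\frac{|\langle u_i,v_i\rangle|}{\sigma_i+\eta}\prec\frac{\sqrt N\,m+N}{|\operatorname{Im}w|}.$$

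For (c), insert the identity
$$(z'-z)\langle u_i,v'_j\rangle=\sigma_i\langle v_i,v'_j\rangle-\sigma'_j\langle u_i,u'_j\rangle$$
into one factor of the numerator of (2.2). Cauchy–Schwarz in $i$ for the first term, and in $j$ for the second, gives $\prec N(m+m')/|z-z'|$. Trivially, (2.2) is also at most $N^4$. Finally, $\|K_z(\hat X-zJ)\|\prec1$ and $\|K_{z'}\|_{\rm HS}^2\prec Nm'$.

For (d), split each $K$ at the index $N^\delta$. The two parts have norms $\le N^{1/2}$ and $\prec N^{(1-\delta)/2}$. By (A3), the product of the two low parts has norm $\prec N^{1-\delta}$.

For (e), part (a) shows that all entries of $(H_z-it)^{-1}$ are $\prec(N\eta)^{-1}\le N^{1/3}$, simultaneously for $t\ge\eta$. The resolvent expansion for a perturbation of size $N^{-2/5}$ therefore converges and preserves this bound. Now use
$$K^2\le\int_\eta^\infty t^{-1}\operatorname{Im}(H_z-it)^{-1}\,dt,$$
bounding the resolvent by $1/t$ for $t\ge1$. ∎

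### 2.3 The regularized logarithm

Fix a smooth radial probability density $\mu$ on $\mathbb C$, supported in the unit disc and positive on $|\zeta|\le1/2$. For $\eta\ge0$ and real $x$, define
$$h_\eta(x)=\int\log|x-\eta\zeta|^2\,\mu(\zeta)\,d^2\zeta,\qquad \varphi_\eta(z)=\sum_ih_\eta(\sigma_i)=\tfrac12\operatorname{Tr}h_\eta(H_z).$$
For $\eta>0$, the function $h_\eta$ is smooth and even, and equals $\log x^2$ for $|x|\ge\eta$. Also $\varphi_0=\log|\det(X-z)|^2$, so $\Delta\varphi_0/4\pi$ is the eigenvalue counting measure.

By Jensen's formula, $h_\eta(\sigma)$ is an average of functions $2\log\max(\sigma,t)$. Hence $\sigma h_\eta'(\sigma)$ is nondecreasing for $\sigma>0$. Moreover $\varphi_\eta$ is subharmonic in $z$, because
$$\sum_i\log\max(\sigma_i,t)=\max_{0\le k\le N}\big\{\log\|\wedge^k(X-z)\|+(N-k)\log t\big\}.$$

Fix a smooth even $\vartheta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Write $\vartheta(NH_z)=\operatorname{diag}(P_z,Q_z)$.

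We use the Helffer–Sjöstrand formula in the following form. Suppose $f$ is smooth and equals a constant multiple of $1/x$ outside a compact set. Then
$$f(x)=\int\frac{\nu(dw)}{x-w},$$
where $\nu$ has compact support and $\int|\operatorname{Im}w|^{-k}|\nu|(dw)<\infty$ for every $k$. This is the Cauchy–Pompeiu formula for an almost analytic extension of $f$ that is holomorphic near infinity.

Applying it to $h_1'/2$ and to $\vartheta$ gives fixed measures $\nu,\nu'$ with
$$\dot\varphi_\eta=\int\operatorname{Tr}(G\dot H_z)\,\nu(dw),\qquad N\vartheta(NH_z)=\int(H_z-w/N)^{-1}\nu'(dw).\tag{2.3}$$
Here the dot denotes any first derivative in $X$ or $z$. All powers of $|\operatorname{Im}w|^{-1}$ are integrable, so we omit them from now on.

Let $\partial_e,\bar\partial_e$ be the Wirtinger derivatives in the entry $X_e$, where $e=(a,b)$. Let $\partial^\alpha$ denote a monomial in them. Our functions are defined on all complex matrices, also in the real case. By (2.1), (2.3) and Lemma 4(a), for $N^{-4/3}\le\eta\le N^{-1}$,
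$$\partial^\alpha\varphi_\eta\prec(N\eta)^{-|\alpha|}\quad(|\alpha|\ge1),\qquad \partial^\alpha\partial_z\varphi_\eta\prec N(N\eta)^{-|\alpha|-1}.\tag{2.4}$$

### 2.4 Cumulant expansion

Call a smooth function $F$ of $X$ *tame* if it has the following two properties.

* Each derivative is bounded by a polynomial in $N$ and $\|X\|$.
* For some $C$ and all $\alpha$, $\partial^\alpha F\prec N^{C+|\alpha|/3}$, simultaneously over the modifications in Lemma 4(e).

By Lemma 4(e), the functions in (2.4) and the entries of $P_z,Q_z$ are tame. Tameness is preserved by derivatives, products, polynomially large sums and multiplication by entries of $X$ or $\bar X$.

In the complex case put $d_e=\partial_e$ and $\bar d_e=\bar\partial_e$. In the real case put $d_e=\bar d_e=\partial_e+\bar\partial_e$. For tame $F$, the cumulant expansion (see [HK]) reads
$$N\,\mathbb E[\bar X_eF]=\mathbb E\,d_eF+\sum_{r=1}^LN^{-r/2}\,\mathbb E\big[p_{r+1}(d_e,\bar d_e)F\big]+O(N^{-D}).\tag{2.5}$$
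Here $p_{r+1}$ is homogeneous of degree $r+1$ with bounded coefficients. The conjugate formula also holds. Any $D$ is reached with a fixed large $L$, since each further Taylor order gains $N^{-1/2+1/3}$. Below, $L$ always denotes a sufficiently large fixed integer.

## 3. Integration by parts below the microscopic scale

From now on, $z$ ranges over a fixed compact subset of $\mathbb D_*$ containing a fixed-width neighbourhood of all the domains $\Omega$. Points are *separated* if their mutual distances are at least $\ell$.

Call a tame function $R$ *regular* if $\partial^\alpha R\prec1$ for every $\alpha$, including $\alpha=0$. Products, derivatives, conjugates and averages of regular functions are regular.

**Lemma 5.** The entries of the following matrices are regular:

1. $NP_z$, $NQ_z$ and $NQ_zX^*P_z$;
2. $N^{3/2}P_zQ_z$;
3. $N^{1+\delta/2}P_zP_{z'}$ and $N^{1+\delta/2}Q_{z'}Q_z$, for separated $z,z'$;
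4. in the real case, $N^{1+\delta/2}\bar P_zP_{z'}$ and $N^{1+\delta/2}Q_{z'}\bar Q_z$, for all $z,z'$.

*Proof.* Use (2.3) with $\eta=1/N$, so that $m\le2$ and all resolvent entries are $\prec1$. This proves the claim for $NP_z$ and $NQ_z$. Hence the rows and columns of $P_z$, $Q_z$ and their derivatives have norm $\prec N^{-1/2}$. Since $\|X\|\prec1$, item 1 follows.

An entry of $N^2P_zQ_z$ is an integral of entries of $GJG'$, where $G,G'$ are resolvents of $H_z$. Any derivative of the integrand is a sum of products of resolvent entries and one entry of $GJG'$. By (2.1) and Lemma 4(a,b), the latter is $\prec\|KJK\|\prec\sqrt N$. This proves item 2.

Item 3 follows in the same way from Lemma 4(d). So does item 4, since $\bar H_z=H_{\bar z}$ for real $X$ and $|\bar z-z'|\gtrsim1$. ∎

A *singular factor at $z$* is a function
$$\psi=\varphi_\eta(z)-\varphi_{\eta'}(z),\qquad N^{-4/3}\le\eta\le\eta'\le N^{-1}.$$
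It is real and tame. By (A1),
$$|\psi|\prec\mathbf 1(\sigma_1(z)\le\eta').\tag{3.1}$$
For a matrix $V$, possibly depending on $X$, write $\partial_V=\sum_eV_e\partial_e$. Define $\bar\partial_V=\sum_eV_e\bar\partial_e$ and $d_V=\sum_eV_ed_e$ likewise. Since $h_\eta-h_{\eta'}$ is supported where $\vartheta(N\,\cdot)=1$, the following identities hold for all $X$:
$$\partial_V\psi=\partial_{P_zVQ_z}\psi,\qquad \bar\partial_V\psi=\bar\partial_{\bar P_zV\bar Q_z}\psi .\tag{3.2}$$

Each derivative of $\psi$ can cost a factor $N^{1/3}$. The next lemma shows that in expectation it costs nothing.

**Lemma 6.** Let $\psi_1,\dots,\psi_p$ be singular factors at separated points $z_1,\dots,z_p$, and let $R$ be regular. For monomials $\alpha_j$ of bounded order and every $D$,
$$\mathbb E\Big[R\prod_j\partial^{\alpha_j}\psi_j\Big]\prec\mathbb E\prod_j|\psi_j|+N^{-D}.$$

*Proof.* Write $[k]$ for any linear combination, with coefficients of bounded total mass, of expressions like the left side with $\sum_j|\alpha_j|\le k$. The regular factor may vary. We claim that for $k\ge1$,
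$$[k]=[k-1]+N^{-\delta/2}[k]+\sum_{r=1}^LN^{-r/2}[k+r]+\text{negligible}.\tag{3.3}$$

Consider one expression of order $k$. After relabelling, and conjugating if necessary, we may write $\partial^{\alpha_1}=\partial^{\gamma_1}\partial_{ab}$. Put $\gamma_j=\alpha_j$ for $j>1$, and set
$$\Psi=\prod_j\partial^{\gamma_j}\psi_j,\qquad V=P_{z_1}e_ae_b^TQ_{z_1}.$$
Then $\Psi$ has order $k-1$, and $\partial_{ab}\psi_1=\partial_V\psi_1$ by (3.2).

Each $N^2V_e$ is regular. So $\partial_V$ and $\bar\partial_V$ are averages of derivatives with regular coefficients, and commuting either with $\partial^{\gamma_j}$ produces only terms $[k-1]$. Up to such terms, our expression is therefore the part of $\mathbb E[R\,d_V\Psi]$ in which $\partial_V$ acts on the first factor.

In the remaining parts, move the new derivative onto $\psi_j$ and apply (3.2). This replaces $V$ by $P_{z_j}VQ_{z_j}$ with $j>1$ or, in the real case, by $\bar P_{z_j}V\bar Q_{z_j}$ with $j\ge1$. By Lemma 5, the entries of these matrices are $N^{-2-\delta/2}$ times regular functions. These parts are thus $N^{-\delta/2}[k]+[k-1]$.

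Finally, apply (2.5) to $F=RV_e\Psi$ and sum over $e$:
$$\mathbb E[R\,d_V\Psi]=\mathbb E\Big[\Big(NR\operatorname{Tr}(X^*V)-\sum_ed_e(RV_e)\Big)\Psi\Big]+\sum_{r=1}^LN^{-r/2}[k+r]+\text{negligible}.$$
Here $N\operatorname{Tr}(X^*V)=N(Q_{z_1}X^*P_{z_1})_{ba}$ is regular. So the first term is $[k-1]$, which proves (3.3).

By (2.4), $N^{-t}[k]\prec N^{C+k/3-t}$ with $C$ depending only on $p$. Each use of (3.3) lowers $k/3-t$ by at least $\min(\delta/2,1/6)$ and keeps $t\ge0$. After boundedly many steps, every term is negligible or of type $[0]$. Terms of type $[0]$ satisfy the stated bound. ∎

**Lemma 7.** For separated $z_1,\dots,z_p$ and $\theta\ge N^{-1/3}$,
$$\mathbb P\big(\sigma_1(z_j)\le\theta/N\text{ for all }j\big)\prec\theta^{2p}.$$

*Proof.* We may assume $\theta\le1/2$. Put $\eta=2\theta/N$ and $h=h_\eta$. The Jacobian of the complex singular value decomposition is $\prod_i\sigma_i\prod_{i<j}(\sigma_i^2-\sigma_j^2)^2$. The Euclidean Laplacian in $X$ is therefore given by
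$$4\sum_e\partial_e\bar\partial_e\varphi_\eta=\sum_i\Big(h''(\sigma_i)+\frac{h'(\sigma_i)}{\sigma_i}\Big)+4\sum_{i<j}\frac{\sigma_ih'(\sigma_i)-\sigma_jh'(\sigma_j)}{\sigma_i^2-\sigma_j^2}.$$
The second sum is nonnegative. The first equals $4\pi\eta^{-2}\sum_i\mu(\sigma_i/\eta)$. Hence
$$\theta^{-2}\,\mathbf 1(\sigma_1\le\theta/N)\lesssim N^{-2}\sum_e\partial_e\bar\partial_e\varphi_\eta .$$
Write $\varphi_\eta=\varphi_{1/N}+\psi$. The derivatives of $\varphi_{1/N}$ are regular by (2.4), and $\psi$ is a singular factor. Multiply the inequalities for $z_1,\dots,z_p$ and take expectations. The right side is $\prec1$ by Lemma 6 and (3.1). ∎

## 4. Replacing the count by a smooth function of the matrix

Take a smooth nonnegative partition of unity $(\chi_\beta)$ associated with the square grid of mesh $\ell$. Its supports have diameter $O(\ell)$, and $|\nabla^k\chi_\beta|\lesssim\ell^{-k}$. Keep only the indices $\beta$ for which
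$$I_\beta=\partial\Omega\cap\operatorname{supp}\chi_\beta$$
is nonempty. Since $\Omega_0$ is Lipschitz, there are $O(nN^{-\kappa})$ such indices. Each $I_\beta$ has length $O(\ell)$ and, for $t\le\ell$, has a $t$-net of size $O(\ell/t)$.

Call two indices *adjacent* if their supports are at distance less than $\ell$. Each index is adjacent to $O(1)$ indices, including itself. Define
$$B(\theta)=\#\{\beta:\ \sigma_1(z)\le\theta/N\text{ for some }z\in I_\beta\}.$$

**Lemma 8.** For $N^{-1/3}\le\theta\le1$, we have $B(\theta)\prec1+n\theta$.

*Proof.* Let $b(z)=\sum_i\vartheta(N\sigma_i/\theta)$. By (A1) and (A2),
$$|\nabla b|\lesssim\frac N\theta\sum_{\sigma_i\le2/N}|\langle u_i,v_i\rangle|\prec\frac{\sqrt N}\theta .$$
This holds simultaneously in $z$, by a grid argument and the polynomial bound on $\nabla^2b$.

Fix a small $\tau>0$ and take a $\theta N^{-1/2-\tau}$-net of each $I_\beta$. If $\beta$ is counted by $B(\theta)$, then $b\ge1$ somewhere on $I_\beta$. Outside a negligible event, it follows that $b>0$ at a net point, so $\sigma_1\le2\theta/N$ there.

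By Lemma 7 and a union bound, $k$ pairwise nonadjacent indices are all counted with probability $\prec(N^{\kappa+\tau}\theta)^k$. Expand $B(\theta)^p$ and choose a maximal nonadjacent subfamily in each $p$-tuple. Each remaining index then has $O(1)$ possible values. Thus
$$\mathbb EB(\theta)^p\prec\sum_{k\le p}(N^\tau n\theta)^k.$$
Markov's inequality completes the proof, since $p$ and $\tau$ are arbitrary. ∎

Put $Z_\eta=\frac1{4\pi}\int_\Omega\Delta\varphi_\eta$, so that $Z_0=\mathcal N_\Omega$. Define
$$\eta_1=N^{-1-1/3},\qquad\eta_2=N^{-1-1/7},\qquad Y=\frac{Z_{\eta_2}-N|\Omega|/\pi}{\sqrt n}.$$

**Proposition 9.** $S-Y\prec N^{-c}$.

*Proof.* **Localization.** Let $(\eta,\eta')$ be $(0,\eta_1)$ or $(\eta_1,\eta_2)$. Put $\psi=\varphi_\eta-\varphi_{\eta'}$ and
$$U_\beta=\frac1{4\pi}\int_\Omega(\chi_\beta\Delta\psi-\psi\Delta\chi_\beta).$$
The function $(1-\sum_\beta\chi_\beta)\mathbf 1_\Omega$ is smooth and compactly supported. Integrating it by parts against $\Delta\psi$ gives
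$$\sum_\beta U_\beta=Z_\eta-Z_{\eta'}.$$
If $\sigma_1>\eta'$ on $I_\beta$, then $\psi$ vanishes near $I_\beta$, and integration by parts gives $U_\beta=0$. So at most $B(N\eta')$ of the $U_\beta$ are nonzero.

We next show that
$$U_\beta\prec N^{2\kappa}.\tag{4.1}$$
For $t\in\{0,\eta_1,\eta_2\}$, we have $\varphi_t-\varphi_{1/N}\prec1$ pointwise, by (A1) and (A4). Hence its $L^1$ norm on a disc of radius $O(\ell)$ is $\prec\ell^2$. For $t=0$, the exceptional points are handled by Cauchy–Schwarz, since $\varphi_0$ has polynomially bounded local $L^2$ norm.

By (2.3) and Lemma 4(b),
$$\Delta\varphi_{1/N}=-4\int\operatorname{Tr}(GJGJ^T)\,\nu(dw)\prec N.$$
Testing against a smooth cutoff shows that the positive measure $\Delta\varphi_t$ has mass $\prec N\ell^2=N^{2\kappa}$ on such a disc. These bounds prove (4.1).

**From $0$ to $\eta_1$.** By (4.1) and Lemma 8,
$$Z_0-Z_{\eta_1}\prec N^{2\kappa}(1+nN^{-1/3})\lesssim N^{-c}\sqrt n .$$

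**From $\eta_1$ to $\eta_2$.** Put $\theta=N^{-1/7}$ and $U=\sum_\beta U_\beta$. Now $\psi$ is smooth, and Green's formula gives
$$U_\beta=\frac1{4\pi}\int_{\partial\Omega}(\chi_\beta\,\partial_{\mathbf n}\psi-\psi\,\partial_{\mathbf n}\chi_\beta)\,|dz|.$$
Since $\psi$ depends only on $X-z$, (3.2) gives
$$\partial_z\psi=-\partial_I\psi=-\partial_{P_zQ_z}\psi.$$
By Lemma 5(2), $N^{-1/2}\partial_{\mathbf n}\psi$ is an average of entry derivatives of $\psi$ with regular coefficients. For pairwise nonadjacent $\beta_1,\dots,\beta_p$, Lemma 6, (3.1) and Lemma 7 therefore give
$$\mathbb E\prod_jU_{\beta_j}\prec(\ell\sqrt N\,\theta^2)^p=(N^\kappa\theta^2)^p.$$
Let $\Sigma_p$ be the sum of $\prod_jU_{\beta_j}$ over all such ordered tuples. Then $\mathbb E\Sigma_p\prec(n\theta^2)^p$.

Expand $\prod_{i<j}\big(1-\mathbf 1(\beta_i,\beta_j\text{ adjacent})\big)$ as a sum over graphs on $\{1,\dots,p\}$, and group by connected components. This gives
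$$\Sigma_p=\sum_{\pi}\prod_{A\in\pi}C_{|A|},$$
where $\pi$ runs over set partitions. Here $C_1=U$. For $j\ge2$, $C_j$ is a sum of products $U_{\beta_1}\cdots U_{\beta_j}$, with bounded coefficients, over tuples that are connected under adjacency. Hence
$$|C_j|\lesssim\sum_\beta|U_\beta|^j\prec N^{2\kappa j}(1+n\theta)\le\omega^j\quad(j\ge2),\qquad \omega:=N^{2\kappa}(1+n\theta)^{1/2}+n\theta^2 .$$
For even $p$, we conclude that
$$\mathbb EU^p\prec\sum_{j<p}\omega^{p-j}\,\mathbb E|U|^j.$$
Hölder's inequality gives $\mathbb EU^p\prec\omega^p$, and so $U\prec\omega$. Finally,
$$\omega/\sqrt n\le N^{2\kappa}(N^{-\varepsilon/2}+N^{-1/14})+N^{1/4-2/7}\lesssim N^{-c}.\qquad∎$$

## 5. Two operators that act weakly on the count

Define
$$\mathcal D=\frac1N\sum_{a,b}X_{ab}\,d_{ab},\qquad \mathcal T=\frac1{N^2}\sum_{a,b,f,g}X_{ab}X_{fg}\,d_{ag}d_{fb},$$
and
$$\mathcal T[Y,Y]=\frac1{N^2}\sum_{a,b,f,g}X_{ab}X_{fg}\,(d_{ag}Y)(d_{fb}Y).$$

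**Lemma 10.** The quantities $\mathcal D^jY$ (for fixed $j\ge1$), $\mathcal TY$ and $\mathcal T[Y,Y]$ are all $\prec N^{-c}$.

*Proof.* Take $\eta=\eta_2$, so that $m\lesssim N^{1/7}$. By Stokes' theorem and (2.3),
$$Z_\eta=\frac1{2\pi i}\oint_{\partial\Omega}\partial_z\varphi_\eta\,dz,\qquad\partial_z\varphi_\eta=-\int\operatorname{Tr}(GJ)\,\nu(dw).\tag{5.1}$$
Summing over dyadic $\theta\in[N^{-1/7},1]$ and using Lemma 8, we get
$$\int_{\partial\Omega}m^2\,|dz|\lesssim\rho_N+\sum_\theta\theta^{-2}\ell B(\theta)\prec N^\kappa\big(N^{-3/14}+nN^{-5/14}\big)\lesssim N^{-c}\sqrt n.\tag{5.2}$$
For the first two claims it thus suffices to show that $\mathcal D^j\partial_z\varphi_\eta$ and $\mathcal T\partial_z\varphi_\eta$ are $\prec m^2$.

*The operator $\mathcal D$.* Let $\tilde X=\hat X$ in the complex case and $\tilde X=\hat X+\hat X^T$ in the real case. Then $N\mathcal DH_z=N\mathcal D\tilde X=\tilde X$. So $\mathcal D^j\operatorname{Tr}(GJ)$ is a bounded combination of the terms $N^{-j}\operatorname{Tr}((G\tilde X)^iGJ)$ with $1\le i\le j$. By (2.1) and Lemma 4(b), each is
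$$\prec N^{-i}(\sqrt N\,m)^{i+1}\lesssim m^2.$$

*The operator $\mathcal T$.* Differentiating (2.3) gives, in the complex case,
$$\mathcal T\varphi_\eta=-N^{-2}\int(\operatorname{Tr}G\hat X)^2\,\nu(dw).$$
In the real case the integrand is instead
$$(\operatorname{Tr}G\hat X)^2+(\operatorname{Tr}G\hat X^T)^2+2\operatorname{Tr}(G\hat XG^T\hat X^T).$$
Apply $\partial_z$, using $\partial_zG=GJG$. By Lemma 4(b), each squared trace contributes $\prec N^{-2}\cdot N\cdot Nm^2=m^2$. In the last term, $G^T$ is a resolvent of $H_{\bar z}$, and $|z-\bar z|\gtrsim1$. By Lemma 4(b,c), it contributes $\prec N^{-2}\cdot\sqrt N\,m\cdot Nm\le m^2$.

*The quadratic term.* We have $d_{ab}\operatorname{Tr}(GJ)=-(A_z)_{N+b,a}$. Here $A_z=GJG$ in the complex case and $A_z=GJG+(GJG)^T$ in the real case. By (5.1), $n\mathcal T[Y,Y]$ is a double boundary integral of $\nu$-integrals of
$$N^{-2}\operatorname{Tr}(A_z\hat XA_{z'}\hat X)\prec N^{-2}\cdot Nmm'\cdot\frac{N(m+m')}{|z-z'|+N^{-3}}\lesssim\frac{N^{3/7}}{|z-z'|+N^{-3}}.$$
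We used Lemma 4(b,c) and, in the real case, $|\bar z-z'|\ge|z-z'|$. The double integral is $\prec\rho_NN^{3/7}=nN^{-1/14}$. ∎

## 6. Comparison with two matching moments

Fix an even $p$ and $1\le q\le p$. Put
$$\Phi=Y^q,\qquad M=1+\mathbb EY^p .$$
The function $\Phi$ is tame and invariant under unitary conjugation of $X$. By Lemma 10 and the product rule,
$$|\mathcal D^j\Phi|+|\mathcal T\Phi|\prec N^{-c}(1+Y^p)\qquad(j\ge1).\tag{6.1}$$

Let $d^\alpha$ denote a monomial in the $d_e,\bar d_e$. Define
$$a_k=\max_{|\alpha|\le k}|\mathbb E\,d^\alpha\Phi|,\qquad \mathcal E_k=N^{-1}+\sum_{r=3}^{L}N^{-r/6}a_{k+r},$$
with $L=L(k)$ large. Since $a_k$ is nondecreasing, $\mathcal E_k$ bounds $N^{-r/2}a_{k+r}$ for $1\le r\le L$. It also bounds $N^{1-r/2}a_{k+r}$ for $3\le r\le L$. By (2.4) and (5.1),
$$a_k\prec N^{C+k/7},\tag{6.2}$$
with $C$ independent of $k$. We will improve this to $a_k\prec M$.

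### 6.1 Approximate invariance

A monomial of order $k$ has $2k$ index slots: a row slot and a column slot for each derivative. A *pairing* is a partition of the slots into pairs. In the complex case we impose one restriction. Call the row slot of a $d$ and the column slot of a $\bar d$ negative, and the other slots positive. Each pair must then contain one slot of each sign.

A pairing $\pi$ *fits* $\alpha$ if paired slots carry equal indices. Let $\alpha_\pi$ be a monomial with the same pattern of bars as $\alpha$, obtained by assigning $k$ distinct indices to the $k$ pairs. By permutation invariance, $\mathbb E\,d^{\alpha_\pi}\Phi$ does not depend on the indices chosen.

**Lemma 11.** For $|\alpha|=k$,
$$\mathbb E\,d^\alpha\Phi=\sum_{\pi\text{ fits }\alpha}\mathbb E\,d^{\alpha_\pi}\Phi+O(\mathcal E_k).$$

*Proof.* Choose a set of $2k+1$ indices containing those of $\alpha$. Let $\mathsf G$ be $U(2k+1)$ in the complex case and $SO(2k+1)$ in the real case, acting on these coordinates.

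Let $\mathbf T(X)$ be the tensor of all $k$-th derivatives of $\Phi$ with these indices and with the bar pattern of $\alpha$. Invariance of $\Phi$ gives
$$\mathbf T(OXO^*)=\varrho(O)\mathbf T(X),\qquad O\in\mathsf G.$$
Here $\varrho$ is a tensor product with one factor for each slot: the standard representation for a positive slot and its conjugate for a negative slot. In the real case all factors are standard.

For a fixed $A$ in the Lie algebra of $\mathsf G$, let $\mathcal V_A$ denote differentiation along the vector field $X\mapsto[A,X]$. With $T=\mathbb E\mathbf T$, we obtain
$$\varrho'(A)T=\mathbb E\,\mathcal V_A\mathbf T.\tag{6.3}$$

In real coordinates $x_i$ for $X$, we have $\mathcal V_A=\sum b_{ij}x_j\,\partial/\partial x_i$. The matrix $(b_{ij})$ is antisymmetric, because conjugation is an isometry. It has $O(N)$ nonzero entries, all bounded.

Apply the cumulant expansion to each $x_j$. The covariance matrix of the $x_i$ is a multiple of the identity, so the second-cumulant terms cancel by antisymmetry. The cumulants of order $r\ge3$ contribute $O(N^{1-r/2}a_{k+r})$. Hence $\varrho'(A)T=O(\mathcal E_k)$.

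The group $\mathsf G$ is connected, and $\varrho$ does not depend on $N$. So $T$ lies within $O(\mathcal E_k)$ of an invariant tensor $T^0$. By the first fundamental theorem of invariant theory [W],
$$T^0=\sum_\pi t_\pi\delta_\pi,$$
where $\delta_\pi$ is the indicator that $\pi$ fits. Determinant invariants do not occur, since there are fewer than $2k+1$ slots. The only pairing that fits $\alpha_\pi$ is $\pi$, so $t_\pi=T^0(\alpha_\pi)$. The lemma follows. ∎

### 6.2 All expected derivatives are bounded

Put $\mathcal L=N^{-2}\sum_ed_e\bar d_e$. The commutator $[d^\alpha,\mathcal D]$ is an $O(1/N)$ multiple of $d^\alpha$. By (2.5), under the expectation a leftmost $\mathcal D$ may be replaced by $\mathcal L$, plus terms equal to $N^{-r/2}$ times an average of derivatives of order $r+2$, with $r\ge1$. Removing the factors $\mathcal D$ one at a time gives
$$\mathbb E\,d^\alpha\mathcal D^j\Phi=\mathbb E\,d^\alpha\mathcal L^j\Phi+O\Big(N^{-1}+\sum_{r=1}^LN^{-r/2}a_{|\alpha|+2j+r}\Big).\tag{6.4}$$

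**Lemma 12.** For every fixed $k$, $a_k\prec M$. Consequently $\mathcal E_k\prec N^{-1/2}M$.

*Proof.* Consider a monomial $\alpha_\pi$ of order $k$. Every index in it occurs exactly twice. So if an entry $(a,b)$ is repeated, it appears as $d_{ab}\bar d_{ab}$, and $a,b$ occur nowhere else.

Suppose there are $j$ such doubled entries. The rest of the monomial, $d^{\alpha'}$, involves $k'=k-2j$ distinct entries and exactly $k'$ distinct indices. Average over the indices of the doubled entries. Choices with a coincidence form a fraction $O(1/N)$, so by (6.4),
$$\mathbb E\,d^{\alpha_\pi}\Phi=\mathbb E\,d^{\alpha'}\mathcal L^j\Phi+O(a_k/N)=\mathbb E\,d^{\alpha'}\mathcal D^j\Phi+O(\mathcal E_k).\tag{6.5}$$

Now use (2.5) to replace each $d_e$ in $\alpha'$ by $N\bar X_e$, and each $\bar d_e$ by $NX_e$. The entries are distinct, so no derivative acts on an inserted factor. By (6.4), the errors are $O(\mathcal E_k)$.

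Averaging over all injective choices of the $k'$ indices gives
$$|\mathbb E\,d^{\alpha_\pi}\Phi|\lesssim|\mathbb E[W\,\mathcal D^j\Phi]|+\mathcal E_k,\qquad W=\sum_{\text{injective}}\ \prod_{e\in\alpha'}X_e^{\sharp},$$
where each $X_e^\sharp$ is $X_e$ or $\bar X_e$.

The polynomial $W$ is multilinear in independent centred entries. It has $O(N^{k'})$ terms, each of size $N^{-k'/2}$, and each set of entries occurs $O(1)$ times. The Marcinkiewicz–Zygmund inequality for multilinear forms therefore bounds all moments of $W$ uniformly in $N$. Thus $W\prec1$. By (6.1), or trivially if $j=0$, we get $\mathbb E[W\mathcal D^j\Phi]\prec M$.

Combining this with Lemma 11, for all orders up to $k$, yields
$$a_k\prec M+\sum_{r=3}^LN^{-r/6}a_{k+r}.$$
Iterate this $t$ times. The terms other than $M$ then have the form $N^{-r/6}a_{k+r}$ with $r\ge3t$. By (6.2) they are $\prec N^{C+k/7-r/42}$, which is at most $1$ for a fixed large $t$. ∎

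### 6.3 The third- and fourth-order terms

**Lemma 13.** Let $a\ne b$, and let $d^\alpha$ be a monomial in $d_{ab},\bar d_{ab}$. Then
$$\mathbb E\,d^\alpha\Phi\prec N^{-1}M\quad\text{if }|\alpha|=3,\qquad\qquad \mathbb E\,d^\alpha\Phi\prec N^{-c}M\quad\text{if }|\alpha|=4 .$$

*Proof.* **Order three.** Choose $a'\notin\{a,b\}$, and let $A$ generate real rotations of the $(a,a')$ plane. Consider the components of $T$ with all column indices equal to $b$ and all row indices in $\{a,a'\}$. On this subspace, $\varrho'(A)$ has eigenvalues $i(\pm1\pm1\pm1)$ and is invertible. By (6.3), it suffices to bound $\mathbb E\mathcal V_A\mathbf T$ for these components.

Expand as in Lemma 11. By Lemma 12, cumulants of order at least four contribute $\prec N^{-1}M$.

The third cumulants give $O(N)$ terms of the form $N^{-3/2}\mathbb E\,d^{\gamma}\Phi$ with $|\gamma|=6$. The three new derivatives involve only $a,a'$ and one summation index $f$. If $f\ne b$, then $b$ occurs exactly three times in $\gamma$, so no pairing fits. Lemmas 11 and 12 then give $\mathbb E\,d^\gamma\Phi\prec N^{-1/2}M$. There are only $O(1)$ terms with $f=b$, and Lemma 12 bounds them. The total is $\prec N^{-1}M$.

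**Order four.** A fitting pairing matches row slots with row slots and column slots with column slots. So $d^{\alpha_\pi}$ has one of the forms
$$d_{ab}\bar d_{ab}\,d_{fg}\bar d_{fg},\qquad\qquad \bar d_{ab}\bar d_{fg}\,d_{ag}d_{fb},$$
with $a,b,f,g$ distinct. By (6.5) and Lemma 12, the first contributes $\mathbb E\mathcal D^2\Phi+O_\prec(N^{-1/2}M)$. By (2.5) and Lemma 12, the second contributes
$$N^2\,\mathbb E[X_{ab}X_{fg}\,d_{ag}d_{fb}\Phi]+O_\prec(N^{-1/2}M)=\mathbb E\mathcal T\Phi+O_\prec(N^{-1/2}M).$$

To justify the last equality, average over distinct indices, and bound the terms of $\mathbb E\mathcal T\Phi$ with coinciding indices by (2.5) and Lemma 12. There are $O(N^3)$ such terms with $(a,b)\ne(f,g)$, each $\prec N^{-4}M$. There are $N^2$ with $(a,b)=(f,g)$, each $\prec N^{-3}M$.

The claim now follows from Lemma 11 and (6.1). ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Differentiate $\mathbb E\Phi(X(s))$ in $s$, and apply the cumulant expansion to the entries of $X$ and $X^{\rm Gin}$. The second-cumulant terms cancel. What remains is
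$$\frac{d}{ds}\mathbb E\Phi=\sum_{a,b}\sum_{r=3}^LN^{-r/2}\,\mathbb E\big[p_{r,s}(d_{ab},\bar d_{ab})\Phi\big]+O(N^{-1}),$$
where $p_{r,s}$ is homogeneous of degree $r$ with coefficients bounded uniformly in $s$.

By Lemma 12, the terms with $a=b$ or $r\ge5$ sum to $\prec N^{-1/2}M$. By Lemma 13, the remaining terms with $r=3$ sum to $\prec N^{-1/2}M$, and those with $r=4$ sum to $\prec N^{-c}M$. After decreasing $c$,
$$\Big|\frac d{ds}\mathbb E\,Y(X(s))^q\Big|\le N^{-c}\big(1+\mathbb E\,Y(X(s))^p\big),\qquad 1\le q\le p.$$

Gronwall's inequality with $q=p$ gives $M(s)\le2M(0)$ for $0\le s\le1$. Integrating for general $q$ then gives
$$|\mathbb EY^q-\mathbb E^{\rm Gin}Y^q|\le2N^{-c}(1+\mathbb E^{\rm Gin}Y^p).$$
By Proposition 9, $\|S-Y\|_{L^p}\prec N^{-c}$ for both ensembles. Hölder's inequality lets us replace $Y$ by $S$, after decreasing $c$ once more. ∎

**Proof of Theorem 1.** By Theorem 2 and the method of moments, it suffices to prove convergence of all moments for the Ginibre ensembles.

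In the real case, this is established in [GLX, Section 3]. For a fixed Lipschitz domain with closure in $\mathbb D_*$, they show that the mean is $N|\Omega|/\pi+O(1)$. They also show that the second cumulant of $N^{-1/4}\mathcal N_\Omega$ tends to $|\partial\Omega|/(2\pi^{3/2})$, and that the higher cumulants tend to zero.

In the complex case, we recall the standard computation. The eigenvalues form a determinantal process with a Hermitian kernel. On compact subsets of the disc, this kernel differs by an exponentially small amount from
$$\frac N\pi\exp\Big(-\frac N2\big(|z|^2+|z'|^2-2z\bar z'\big)\Big);$$
see [BYY, Section 4]. So the mean is $N|\Omega|/\pi+o(1)$, and
$$\operatorname{Var}\mathcal N_\Omega=\frac{n^2}{\pi^2}\int_{\mathbb C}e^{-|y|^2}\,\big|\Omega_0\setminus(\Omega_0+y/n)\big|\,d^2y+o(1).$$

For a Lipschitz domain, $n|\Omega_0\setminus(\Omega_0+y/n)|$ is at most $|y||\partial\Omega_0|$ and tends to $\int_{\partial\Omega_0}(y\cdot\mathbf n)_+$. Since $\int e^{-|y|^2}(\operatorname{Re}y)_+\,d^2y=\sqrt\pi/2$, dominated convergence gives
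$$\operatorname{Var}\mathcal N_\Omega\sim\frac{n|\partial\Omega_0|}{2\pi^{3/2}}=\frac{\sqrt N\,|\partial\Omega|}{2\pi^{3/2}}.$$

Finally, $\mathcal N_\Omega$ is distributed as a sum of independent Bernoulli variables [HKPV]. Each of its cumulants of order at least two is therefore $O(\operatorname{Var}\mathcal N_\Omega)$. Since the variance diverges, all normalized moments converge to the Gaussian ones. ∎

**Proof of Corollary 3.** Theorem 1 holds for arbitrary sequences $z_N,\rho_N$. So each moment of $S$ is bounded uniformly over discs of radius at least $N^{-1/2+\varepsilon}$ in a compact subset of the unit disc. Apply Markov's inequality and a union bound to centres and radii on a grid of mesh $N^{-2}$.

Any disc of radius at least $2N^{-1/2+\varepsilon}$ lies between two grid discs whose areas differ by $O(N^{-2})$. Any smaller disc lies in a grid disc containing $O(N^{2\varepsilon})$ eigenvalues. Taking $\varepsilon<\tau/2$ completes the proof. ∎
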